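\documentclass[11pt,twoside]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\zz}{\mathfrak z}
\newcommand{\qed}{\quad \textbf{q.e.d.}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sing}{Sing}

\title{Finite groups of diffeomorphisms of $S^n$\\ which do not embed in $O(n+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that a finite group acting smoothly and effectively on $S^n$ need not be isomorphic to a subgroup of $O(n+1)$. There are examples for $n=5$, the lowest possible dimension for orientation-preserving actions, and for almost all odd $n$.
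\end{abstract}

\section{Introduction}

A smooth action of a finite group on a sphere can be far from linear. For example, Petrie \cite{Pet} constructed free actions of metacyclic groups which have no free linear action. His groups do, however, have effective linear actions on the same spheres. This leaves the question whether smooth actions produce any new \emph{groups}: is every finite subgroup of $\mathrm{Diff}(S^n)$ isomorphic to a subgroup of $O(n+1)$?

For $n\le 3$ the answer is yes, since smooth actions are conjugate to linear ones (see \cite{DL} for $n=3$). In dimension 4, work of Mecchia and Zimmermann \cite{MZ} was completed by Chen, Kwasik and Schultz.

\begin{thm}[\cite{CKS}]\label{four}
A finite group of orientation-preserving diffeomorphisms of $S^4$ is isomorphic to a subgroup of $SO(5)$.
\end{thm}

For topological actions the answer is no.

\begin{thm}[\cite{Zim}]
For each $n>5$ there is a finite group of homeomorphisms of $S^n$ which is not isomorphic to a subgroup of $O(n+1)$.
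\end{thm}

Zimmermann's actions come from the double suspension theorem and are not locally linear. He leaves the smooth case open, and we know of no earlier smooth example in any dimension. Our first result gives one in the lowest dimension allowed by theorem \ref{four} for orientation-preserving actions.

\begin{thm}\label{mthm}
Let $G$ be the group of order $3^3\cdot 7\cdot 223$ with generators $x,y,a,b$ and relations
\begin{gather*}
x^7=y^{223}=[x,y]=a^9=b^3=1,\qquad bab^{-1}=a^4,\\
axa^{-1}=x^4,\qquad bxb^{-1}=x^2,\qquad aya^{-1}=byb^{-1}=y^{39}.
\end{gather*}
Then $G$ acts smoothly on $S^5$, freely outside finitely many circles. It has no faithful real representation of dimension less than $12$.
\end{thm}

This group belongs to a family, which gives the main result.

\begin{thm}\label{nthm}
Let $N\ge 3$ be odd with smallest prime factor $\ell$, let $m\ge 1$, and let $n=2Nm-1$. There are infinitely many groups of odd order which act smoothly and effectively on the standard sphere $S^n$ and have no faithful real representation of dimension less than $2N\ell$. If $m<\ell$, these groups do not embed in $O(n+1)$.
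\end{thm}

\begin{cor}\label{mcor}
The group $\mathrm{Diff}(S^n)$ has finite subgroups which do not embed in $O(n+1)$ for every odd $n\ge5$ with $n\not\equiv 7 \pmod 8$, and for all odd $n$ outside a set of density zero. If $(n+1)/2$ is an odd prime, it has finite subgroups without faithful real representations of dimension less than $(n+1)^2/2$.
\end{cor}

\bigskip

We follow the scheme by which Olbermann \cite{Olb} constructs conjugations on 6-manifolds. One prescribes the action near the singular set, and looks for the orbit space of the complement in a bordism class relative to the boundary. Surgery succeeds once the middle-dimensional homology is known to be free over the group ring. Finally one passes to the covering of the bordism to find out which manifold has been produced.

For our groups, freeness is a number-theoretic condition. They are odd order analogues of the Milnor groups $Q(8p,q)$, with rank two in place of periodic cohomology. To compute the obstruction we use Reidemeister torsion at each prime, a method developed for periodic groups by Wall \cite{WPer}, Milgram \cite{Mil} and Madsen \cite{Mad}. The idea of assembling an action from different linear spheres at different primes goes back to the space form problem \cite{SwP,MTW}; see \cite{HY} for a version with singular orbits.

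\bigskip

We do not decide the question for even $n\ge 6$, for the remaining $n\equiv 7\pmod 8$, or for orientation-reversing actions on $S^4$.

\section{Construction of actions on homotopy spheres}

\subsection{The groups and their linear spheres}\label{groups}

Fix $N,\ell,m,n$ as in theorem \ref{nthm}, and an integer $s$ with $2\le s\le\ell$. Write $n=2k+1$, so that $k=Nm-1\ge2$. Let
$$Q=\langle a,b\mid a^{N^2}=b^N=1,\ bab^{-1}=a^{1+N}\rangle,\qquad z=a^N,\qquad Z=\langle z\rangle .$$
Then $Z$ is central and $Q/Z\cong(\Z/N)^2$. Since $N$ is odd, $(ab^i)^N=z$. So the subgroups $Q_i=\langle ab^i\rangle$, for $1\le i\le s$, are normal and cyclic of order $N^2$, and $b$ acts on them by the power $1+N$. For $i\ne j$ the difference $i-j$ is prime to $N$, hence $Q_i\cap Q_j=Z$ and $Q_iQ_j=Q$.

Let $p_1,\dots,p_s$ be distinct primes of the form $p_i=1+Ne_i$. Let $P_i$ be cyclic of order $p_i$, with an action of $Q$ whose kernel is $Q_i$. We define
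$$A=P_1\times\dots\times P_s,\qquad G=A\rtimes Q .$$
The \emph{support} of an irreducible character of $G$, or of $A$, is the set of $i$ such that $P_i$ is not in its kernel. The irreducible characters of $G$ whose support has at least two elements are the $\Ind_{A\times Z}^G(\varphi\varepsilon)$, where $\varphi$ is a character of $A$ with that support and $\varepsilon$ is a character of $Z$. We identify $\varepsilon$ with the root of unity $\varepsilon(z)$.

\begin{lem}\label{dim}
A faithful real representation of $G$ has dimension at least $2Ns$.
\end{lem}
\textbf{Proof:}
Consider the characters of $A$ in the complexification. Either one of them has at least two elements in its support, and so has a $Q$-orbit of length $N^2\ge Ns$. Or for each $i$ there is an orbit of length $N$ with support $\{i\}$. The complex conjugate orbits occur as well. They are different from the given ones because $|G|$ is odd.
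\qed

\bigskip

The subgroups $G_0=Q$ and $G_i=P_i\rtimes Q$ are retracts of $G$, and we regard their representations as representations of $G$. The group $C_i=P_i\times Q_i$ is cyclic and normal of index $N$ in $G_i$. Let $V_i$ be the representation of $G_i$ induced from a faithful character of $C_i$ which sends $z$ to $e^{2\pi\sqrt{-1}/N}$. The character of $V_i|_Q$ vanishes outside $Z$. Thus $V_0=V_i|_Q$ does not depend on $i$. We obtain oriented $n$-dimensional $G$-spheres
$$S_i=S(V_i^{\oplus m}),\qquad 0\le i\le s,$$
which all agree as $Q$-spaces. The group $C_i$ acts freely on $S_i$.

Let $I\ne1$ be an isotropy group of $Q$ on $S_0$. It meets every $Q_i$ trivially, so
\begin{equation}\label{free}
I\text{ acts freely on }A\setminus\{1\}.
\end{equation}
The character of $V_0$ gives $\dim_{\mathbb C}V_0^I=N/|I|\le N/3$. Hence the singular set $\Sing S_0$ of the $Q$-action has codimension at least $4Nm/3\ge k+2$. A non-trivial isotropy group of $G_i$ on $S_i$ has order dividing $N$. It is therefore conjugate into $Q$ by an element of $P_i$, which is unique by (\ref{free}). So the singular set of $G_i$ on $S_i$ is $G_i\times_Q\Sing S_0$.

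\subsection{Outline of the construction}

Since $|A|\equiv1\pmod N$, we can choose integers $c_j$ with
\begin{equation}\label{degree}
|A|+\sum_{j=1}^s c_j\,\frac{N|A|}{p_j}=1 .
\end{equation}
The construction starts from the oriented $G$-manifold
$$M=(G\times_QS_0)\ \sqcup\ \coprod_{j=1}^s c_j\,(G\times_{C_j}S_j),$$
where a negative coefficient means copies with the opposite orientation. All summands but the first are free.

The virtual representation $\eta=m(V_1+\dots+V_s-(s-1)V_0)$ restricts to $mV_j$ on the subgroup $G_j$, for $0\le j\le s$. So $TM\oplus\R$ is equivariantly stably isomorphic to $M\times\eta$. If we forget the action, this is the framing of a union of spheres which extends over discs.

For a closed oriented $n$-dimensional $G$-manifold $M$, let $K(M)$ be the complex
$$\Z\longrightarrow C_n(M)\longrightarrow\dots\longrightarrow C_0(M)\longrightarrow\Z,$$
where the first map is the fundamental cycle and the last one is the augmentation. It is acyclic exactly if $M$ is a homology sphere. We call a complex \emph{perfect} (respectively \emph{finite}) if it is quasi-isomorphic to a bounded complex of finitely generated projective (respectively free) modules.

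\begin{thm}\label{surgery}
If $K(M)$ is finite over $\Z G$, then surgeries on free orbits, compatible with the stable isomorphism to $\eta$, turn $M$ into a homotopy sphere with a smooth effective $G$-action.
\end{thm}

Our criterion for finiteness involves cyclotomic numbers. Let $\mu_j\subset(\Z/p_j)^\times$ be the subgroup of order $N$. For a primitive $p_j$-th root of unity $\zeta$ and an $N$-th root of unity $\varepsilon$, put
$$\delta_j(\zeta,\varepsilon)=\prod_{t\in\mu_j}(1-\varepsilon\zeta^t)(1-\varepsilon^{-1}\zeta^{-t}).$$

\begin{defi}
The sequence $p_1,\dots,p_s$ is admissible if
\begin{itemize}
\item[(A1)] each $e_i=(p_i-1)/N$ is prime to $N$,
\item[(A2)] for $j\ne i$, the multiplicative order of $p_j$ modulo $p_i$ is prime to $N$,
\item[(A3)] for $j<i$, the multiplicative order of each $\delta_j(\zeta,\varepsilon)$ modulo each prime above $p_i$ is prime to $N$.
\end{itemize}
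\end{defi}

\begin{thm}\label{finite}
If the primes are admissible, then $K(M)$ is finite.
\end{thm}

We prove theorem \ref{surgery} now. In section 3 we prove theorem \ref{finite}, find admissible primes, and arrange that the homotopy sphere is the standard one.

\subsection{Proof of theorem \ref{surgery}}

Let $U$ be a smooth invariant regular neighbourhood of the singular set of $M$, and let $W=(M\setminus\mathrm{int}\,U)/G$. The stable tangent bundle of $W$ is pulled back from the virtual bundle over $BG$ defined by $\eta$. By surgery below the middle dimension in the interior of $W$ (\cite{SCM}, Theorem 1.2), we make $W\to BG$ a $k$-connected map. Then the $G$-cover $\widetilde W$ is $(k-1)$-connected. Put $M'=U\cup\widetilde W$.

The trace of the surgeries is obtained from either end by attaching free orbits of handles. Hence $K(M')$ is still finite. The singular set has codimension at least $k+2$, so the pair $(U,\partial U)$ is $(k+1)$-connected. Therefore $M'$ is $(k-1)$-connected. The homology of $K(M')$ lies in degrees $k$ and $k+1$, and is torsion free in degree $k+1$.

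Attach finitely many free orbits of $(k+1)$-cells to $\widetilde W$ to obtain a $k$-connected complex $Y_1$, and let $X_1=U\cup Y_1$. The module $H_{k+1}(X_1)$ is $\Z$-free. It is the only homology of the cone of a map from a free module to $K(M')$. So it has a finite free resolution. A $\Z G$-lattice of finite projective dimension is projective, hence $H_{k+1}(X_1)$ is stably free. After adding trivially attached orbits of $(k+1)$-cells it is free.

The map $\pi_{k+1}(Y_1)\to\pi_{k+1}(X_1)=H_{k+1}(X_1)$ is onto. Attach free orbits of $(k+2)$-cells to $Y_1$ along lifts of a basis, and call the result $Y$. Then $X=U\cup Y$ is homotopy equivalent to $S^n$, and the inclusion $M'\to X$ has degree one.

Since $X$ and $(U,\partial U)$ satisfy Poincar\'e duality over $\Z$, so does $(Y,\partial U)$, by excision and the five lemma. As $Y$ is simply-connected, $(Y/G,\partial W)$ is a finite oriented Poincar\'e pair with fundamental group $G$. The bundle data come from $BG$, so the inclusion
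$$(W,\partial W)\longrightarrow(Y/G,\partial W)$$
is a degree one normal map, which is the identity on the boundary. Its surgery obstruction lies in $L^h_n(\Z G)$. By a theorem of Bak \cite{Bak}, this group is zero when $n$ and $|G|$ are odd. Since $n\ge5$, we obtain a homotopy equivalence $W_0\to Y/G$ by surgery in the interior. Then $\Sigma=U\cup\widetilde W_0$ is homotopy equivalent to $X$. The action on $\Sigma$ is smooth, and has the same singular set as the action on $M$.
\qed

\section{Analysis of the obstruction and of the resulting spheres}

\subsection{Reidemeister torsion and the class group}

Let $r$ be a prime, and let $\Z_r\subset\Q_r$ be the $r$-adic integers and numbers. We write $\zz(\Q G)$ for the centre of $\Q G$. Its units are the Galois-equivariant functions from irreducible characters to non-zero algebraic numbers, and we extend such functions multiplicatively to all characters. An element of $\zz(\Q G_i)^\times$ is extended to $G$ by the value $1$ on irreducible characters which do not factor through $G_i$. Let $U_r\subset\zz(\Q_rG)^\times$ be the image of $K_1(\Z_rG)$ under the reduced norm. It is an open subgroup of the group of elements whose values are all units, and equals this group if $r\nmid|G|$.

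We recall the idelic description of the class group (\cite{CR}, \S49 and \S52; \cite{WPer}). As $G$ has no quaternionic irreducible representations, it reads
$$\widetilde K_0(\Z G)\ \cong\ \Big(\bigoplus_r\zz(\Q_rG)^\times/U_r\Big)\Big/\ \zz(\Q G)^\times .$$
The involution $[P]\mapsto-[P^*]$ corresponds to the involution $x\mapsto\bar x$ induced by $g\mapsto g^{-1}$.

Suppose that a bounded complex $C$ is given with an isomorphism $\gamma:C_{ev}\to C_{odd}$, and with an isomorphism $h:H_{ev}\to H_{odd}$ of its rational homology. Then it has a Reidemeister torsion, which we regard as a central unit by the reduced norm. Torsion is multiplicative in exact sequences, up to signs and the torsion of the homology sequence. If $C$ is perfect over $\Z G$ and $h$ is given, let $\alpha_r$ be the torsion of a projective model of $C\otimes\Z_r$, with $\gamma$ defined over $\Z_rG$. Then $(\alpha_r)$ represents the finiteness obstruction $[C]$, up to a universal sign.

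Call $x\in\zz(\Q_rG)^\times$ \emph{negligible} if $x^d\in U_r$ for some $d$ prime to $N$. Signs are negligible, and we ignore them.

\bigskip

Regard $S_i$ as a finite $G_i$-complex. Its fixed sets are odd-dimensional spheres or empty, so it has equally many even and odd cell orbits of each type. We define $\gamma$ by matching these orbits. On the singular set $G_i\times_Q\Sing S_0$ we use the cells and the matching induced from $S_0$. Let $h$ send the class of a point to the fundamental class. We obtain torsions $\tau_i\in\zz(\Q G_i)^\times$, and we put
$$\Delta_i=\tau_i\bar\tau_i\quad(0\le i\le s),\qquad u_i=\Delta_i/\Delta_0\quad(1\le i\le s).$$

\begin{lem}\label{local}
The complex $K(M)$ is perfect. Up to sign and up to negligible factors at finitely many primes, $2[K(M)]$ is represented by the idele which is $\Delta_0$ at the primes dividing $N$, is $\Delta_i$ at $p_i$, and is $1$ elsewhere.
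\end{lem}
\textbf{Proof:}
We first define $G$-maps $f_i:M\to S_i$ for $0\le i\le s$. On $G\times_QS_0$ we use the identification $S_0=S_i$ of $Q$-spaces. On $G\times_{C_j}S_j$ we need a $C_j$-map $S_j\to S_i$. For $i=j$ we take the identity. For $i\ne j$, choose $d_j>0$ with $d_j\equiv0\pmod{p_j}$ and $d_j\equiv1\pmod{|G|/p_j}$. The characters of $C_j$ in $V_i$ are the $d_j$-th powers of those in $V_j$, so we raise each coordinate to the power $d_j$ and normalize. By (\ref{degree}), the degree $D_i$ of $f_i$ satisfies $D_0\equiv1\pmod{N^3}$, and $D_i\equiv1\pmod{p_i}$ for $i\ge1$.

Let $r$ divide $|G|$. Take $i=0$ if $r\mid N$, and otherwise let $r=p_i$. Since $D_i$ is a unit in $\Z_r$, the complex $K(M)\otimes\Z_r$ is quasi-isomorphic to the fibre of
$$f_i:C_*(M;\Z_r)\to C_*(S_i;\Z_r).$$
If $r=p_i$, all isotropy groups on both sides have order prime to $r$, so both complexes are projective. If $r\mid N$, we split by the central idempotent $e_A=|A|^{-1}\sum_{x\in A}x$. On the factor $1-e_A$ the target is zero, and the source is projective by (\ref{free}). On the factor $e_A$, the summand $G\times_QS_0$ maps isomorphically onto the target, and the other summands are projective. Thus $K(M)$ is perfect at all primes dividing $|G|$, and hence perfect.

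Match the cell orbits of $M$, using the induced matching on $G\times_QS_0$. Choose isomorphisms $h$ for $M$ and for $K(M)$. The description above gives
$$\alpha_r=c\,\tau_i^{-1}D_i^{\pm1}\quad\text{modulo }U_r .$$
Here $D_i$ is placed at the trivial character. The element $c\in\zz(\Q G)^\times$ combines the torsion of $M$ with the comparison of the two choices of $h$, and does not depend on $r$. The factor $D_i$ is the reduced norm of the unit $1+\frac{D_i-1}{|G|}\sum_gg$ of $\Z_rG$, so it lies in $U_r$.

For $r\nmid|G|$ we replace $f_i$ by a degree one chain map to the complex with $\Z_r$ in degrees $0$ and $n$, and get $\alpha_r=c$. Finally, Poincar\'e duality in the odd dimension $n$ shows that $[K(M)]$ is fixed by the involution. So $2[K(M)]$ is represented, up to sign, by $(\alpha_r\bar\alpha_r)$.
\qed

\begin{lem}\label{values}
Let $1\le j\le s$.
\begin{itemize}
\item[(a)] The values of $\Delta_0$ are units away from $N$, and those of $\Delta_j$ are units away from $Np_j$.
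\item[(b)] The element $u_j$ is negligible at each $r\mid N$.
\item[(c)] There is a generator $x_j$ of $P_j$ such that for all characters $\varphi\ne1$ of $P_j$ and $\varepsilon$ of $Z$,
$$\Delta_j\big(\Ind_{P_j\times Z}^{G_j}\varphi\varepsilon\big)=\delta_j(\varphi(x_j),\varepsilon)^m .$$
\item[(d)] For $i\neq j$ and a character $\lambda$ of $Q_i$, the value $u_j(\Ind_{Q_i}^Q\lambda)$ is $1$ or $p_j^{-2m}$.
\end{itemize}
\end{lem}
\textbf{Proof:}
(a) Away from the order of $G_0$, respectively $G_j$, chains and homology are projective, and $\gamma$ and $h$ are integral isomorphisms.

(b) The ring $\Z_rG_j$ is a direct factor of $\Z_rG$, and $\Z_rQ$ is a direct factor of $\Z_rG_j$. On the complement of $\Z_rQ$, the chains of $S_j$ form an acyclic projective complex, so their torsion is the reduced norm of a unit. On $\Z_rQ$, the map $G_j\times_QS_0\to S_j$ gives a quasi-isomorphism from the chains of $S_0$ to those of $S_j$. It preserves $h$. On singular cells it is an isomorphism preserving $\gamma$. So $\tau_j/\tau_0$ is the torsion of an acyclic free complex on this factor.

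(c) Evaluating on an induced character amounts to restricting the action. The cyclic group $P_j\times Z$ acts freely on $S_j$. Since $p_j\equiv1\pmod N$, the element rotating the first coordinate by $2\pi/(Np_j)$ has the form $x_jz$. The corresponding elements for all the coordinates are the $x_j^tz$ with $t\in\mu_j$, each $m$ times. Now use the formula for the torsion of a lens space (\cite{Mi}, \S12).

(d) We have
$$\Ind_{Q_i}^{G_j}\lambda=\Ind_{Q_i}^Q\lambda+\sum_\varphi\Ind_{P_j\times Z}^{G_j}\varphi\varepsilon,$$
where $\varepsilon=\lambda|_Z$, and $\varphi$ runs over representatives of the $Q$-orbits of non-trivial characters of $P_j$. The value of $\Delta_j$ on the left hand side is $\Delta_0(\Ind_{Q_i}^Q\lambda)$, because $S_j$ and $S_0$ are the same free $Q_i$-sphere. By (c),
$$u_j(\Ind_{Q_i}^Q\lambda)=\prod_{\zeta^{p_j}=1,\ \zeta\ne1}|1-\varepsilon\zeta|^{-2m}=|1+\varepsilon+\dots+\varepsilon^{p_j-1}|^{-2m}.$$
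The sum is $p_j$ for $\varepsilon=1$, and $1$ otherwise.
\qed

\bigskip

At $p_i$, negligibility can be read off from congruences. Put $A'=\prod_{j\ne i}P_j$, $G'=A'Q$ and $G''=A'Q_i$. Then $G=P_i\rtimes G'$. The irreducible characters of $G$ are those of $G'$, together with
$$\chi_{\psi,\nu}=\Ind_{P_i\times G''}^G(\psi\nu),$$
for characters $\psi\ne1$ of $P_i$ and irreducible characters $\nu$ of $G''$. The restriction of $\chi_{\psi,\nu}$ to $G'$ is $\chi_\nu=\Ind_{G''}^{G'}\nu$.

\begin{lem}\label{congruence}
Let $v\in\zz(\Q_{p_i}G)^\times$ have unit values. If the residue classes of all the quotients $v(\chi_{\psi,\nu})/v(\chi_\nu)$ have order prime to $N$, then $v$ is negligible.
\end{lem}
\textbf{Proof:}
The ring $\Z_{p_i}G'$ is a product of matrix rings over rings of integers. So it has a unit whose reduced norm agrees with $v$ on the characters of $G'$. Regarded as a unit of $\Z_{p_i}G$, its reduced norm has the value $v(\chi_\nu)$ on $\chi_{\psi,\nu}$. After dividing by this element and taking a power prime to $N$, all values of $v$ have residue class $1$. Such elements form a pro-$p_i$-group, so a further $p_i$-power lies in the open subgroup $U_{p_i}$.
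\qed

\subsection{Proof of theorem \ref{finite}}

The product $\Delta_0u_1\cdots u_s$ has the same valuations as the idele of lemma \ref{local}, but it need not satisfy the congruences. We correct it by cyclotomic units on the characters which factor through none of the $G_i$. Define
$$w_j(\zeta,\varepsilon)=\delta_j(\zeta,\varepsilon)^{e_j}\quad(\varepsilon\ne1),\qquad w_j(\zeta,1)=\delta_j(\zeta,1)^{e_j}/p_j^2 .$$
These numbers are global units. For $\varepsilon\ne1$ this holds because the order of $\varepsilon\zeta$ is not a prime power, and for $\varepsilon=1$ because $Ne_j=p_j-1$. Moreover
\begin{equation}\label{one}
w_j(\zeta,\varepsilon)\equiv1\pmod{1-\zeta}.
\end{equation}
Indeed, for $\varepsilon\ne1$ the residue class is the $(p_j-1)$-th power of $(1-\varepsilon)(1-\varepsilon^{-1})\in\F_{p_j}^\times$. For $\varepsilon=1$ use the congruences $(1-\zeta^t)/(1-\zeta)\equiv t$, $\prod_{t\in\mu_j}t\equiv1$ and $(1-\zeta)^{p_j-1}/p_j\equiv-1$, and the fact that $e_j$ is even.

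Let $E=e_1\cdots e_s$, which is prime to $N$ by (A1). We define $w\in\zz(\Q G)^\times$ as follows. If the support of $\varphi$ has at least two elements, and $j$ is the largest of them, put
$$w\big(\Ind_{A\times Z}^G\varphi\varepsilon\big)=w_j(\varphi(x_j),\varepsilon)^{mE/e_j}.$$
On all other irreducible characters put $w=1$. This is well defined and Galois-equivariant. Let
$$\beta=(\Delta_0u_1\cdots u_s)^E\,w\ \in\ \zz(\Q G)^\times .$$
We claim that $\beta$ agrees at every prime with the $E$-th power of the idele of lemma \ref{local}, up to a negligible factor. If $r\nmid|G|$, then $\beta\in U_r$ by lemma \ref{values}(a).

\bigskip

Let $r\mid N$. By lemma \ref{values}(b), it suffices to show $w\in U_r$. Let $R$ be the direct factor of $\Z_r[A\times Z]$ belonging to the characters of $A$ with a fixed support of at least two elements, and let $j$ be the largest element. The group $Q/Z$ permutes these characters freely, and $r\nmid|A|$. So $R$ is an unramified Galois extension of $R^Q$ with group $Q/Z$. On this factor $w$ is given by
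$$\Big(\prod_{t\in\mu_j}(1-x_j^tz)(1-x_j^{-t}z^{-1})\Big)^{mE}\ \big(1+e_j(1+z+\dots+z^{N-1})\big)^{-2mE/e_j}.$$
Both expressions in parentheses lie in $R^Q$ and have values which are units at $r$, so they are units of $R^Q$. The norm $R^\times\to(R^Q)^\times$ is onto, since it is onto for finite fields and the rings are complete. The reduced norm of an element of $R^\times$ is its norm to $R^Q$. Hence $w\in U_r$.

\bigskip

Let $r=p_i$. We apply lemma \ref{congruence} to
$$v=\beta/\Delta_i^E=w\prod_{j\ne i}u_j^E,$$
whose values are units at $p_i$. If $\nu$ is trivial on $A'$, it is a character of $Q_i$. Then $v(\chi_{\psi,\nu})=1$, and $v(\chi_\nu)$ is a product of powers of the $p_j$ with $j\ne i$, by lemma \ref{values}(d). So (A2) applies.

Otherwise $\nu=\Ind_{A'\times Z}^{G''}(\varphi\varepsilon)$ with $\varphi\ne1$. Let $j$ be the largest element of the support of $\varphi$. Then
$$v(\chi_\nu)=\delta_j(\varphi(x_j),\varepsilon)^{mE}\quad\text{up to a power of }p_j .$$
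This is lemma \ref{values}(c) if the support is $\{j\}$, and the definition of $w$ if it is larger. There are two cases.
\begin{itemize}
\item If $j>i$, the same formula holds for $v(\chi_{\psi,\nu})$. The quotient is a power of $p_j$, and (A2) applies.
\item If $j<i$, then $v(\chi_{\psi,\nu})$ is a power of $w_i(\psi(x_i),\varepsilon)$, and has residue class $1$ by (\ref{one}). The residue class of $v(\chi_\nu)$ has order prime to $N$ by (A2) and (A3).
\end{itemize}
This proves the claim. Hence $[K(M)]$ has order prime to $N$.

\bigskip

Now let $r\nmid N$. By Swan's induction theorem \cite{SwI}, the $r$-primary part of $\widetilde K_0(\Z G)$ is detected on the subgroups which are extensions of an $r$-group by a normal cyclic group of order prime to $r$. The Sylow $r$-subgroup of $G$ is normal and cyclic, so these subgroups are cyclic. By (\ref{free}), a cyclic subgroup $H$ either acts freely on $M$ or is conjugate into $Q$.

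As a $Q$-manifold, $M$ is the product of $S_0$ with a finite set. The projection to $S_0$ has degree one by (\ref{degree}). One component maps isomorphically, and $Q$ acts freely on the union of the others. So $K(M)$ is finite over $\Z Q$.

Suppose that $H$ acts freely. The perfect complex $K(M)$ has a projective model in degrees at most $n$. So its projection to the copy of $\Z$ in degree $n+1$ is zero in the derived category, and $K(M)$ lifts to $C_*(M)$. The cone of this lift is a perfect $\Z H$-complex with the homology of $S^n$, that is, a periodic projective resolution. For a cyclic group such a complex is finite \cite{SwP}. Since $C_*(M)$ is finite over $\Z H$, so is $K(M)$.

Thus all primary parts of $[K(M)]$ vanish.
\qed

\subsection{Choosing the primes and identifying the sphere}

\begin{lem}\label{primes}
There are infinitely many admissible sequences $p_1,\dots,p_s$.
\end{lem}
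\textbf{Proof:}
Suppose that $p_1,\dots,p_{i-1}$ have been chosen. Let $F$ be the cyclotomic field of the $Np_1\cdots p_{i-1}$-th roots of unity. Let $L$ be obtained from $F$ by adjoining the $N$-th roots of all $p_j$ and all $\delta_j(\zeta,\varepsilon)$ with $j<i$. It is Galois over $\Q$.

For a prime $r\mid N$, the field $L$ contains no primitive $rN$-th root of unity. Otherwise Kummer theory would give $\omega=dy^N$, with $\omega$ a primitive $r$-th root of unity, $y\in F$, and $d$ real. Then $(y/\bar y)^N=\omega^2$. But the $N$-th power of a root of unity in $F$ has order prime to $r$.

So there is an automorphism of $L(e^{2\pi\sqrt{-1}/N^2})$ over $L$ which raises $N^2$-th roots of unity to the power $1+N$. By Chebotarev's theorem, infinitely many primes $p_i\equiv1+N\pmod{N^2}$ split completely in $L$. Such a prime satisfies (A1), and $p_i\equiv1\pmod{p_j}$ for $j<i$. The numbers $p_j$ and $\delta_j(\zeta,\varepsilon)$ reduce to $N$-th powers in $\F_{p_i}^\times$, so their orders divide $e_i$. This gives (A2) and (A3).
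\qed

\bigskip

For admissible primes, theorems \ref{surgery} and \ref{finite} give an action on a homotopy sphere $\Sigma=U\cup\widetilde W_0$. Take the $G$-cover of the bordism from the original $W$ to $W_0$, and glue in $U\times[0,1]$. Forgetting the action, we obtain a framed bordism from $M$ to $\Sigma$. Since $M$ bounds a union of framed discs, $\Sigma$ lies in the group $bP_{n+1}$ of \cite{KM}.

If $n\equiv1\pmod4$, this group has order at most $2$. We form the equivariant connected sum with $|G|$ copies of $\Sigma$ along a free orbit. The result is $S^n$, because $|G|+1$ is even.

If $n\equiv3\pmod4$, the group $bP_{n+1}$ is generated by the boundary of a framed manifold of signature $8$. For $|G|$ odd and an irreducible character $\chi\ne1$, the character $4(\chi+\bar\chi)$ is the multisignature of an element of $L^s_0(\Z G)$ (\cite{WVI}, \S2.4; \cite{HT}, \S10). Take $\chi$ of degree one, and realize this element by a normal bordism of $W_0$ relative to the boundary (\cite{SCM}, Theorem 10.4). Its cover, with $U\times[0,1]$ glued in, is a framed bordism of signature $8$ from $\Sigma$ to another homotopy sphere with an effective $G$-action. Repeating this step, we reach $S^n$.

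With $s=\ell$, lemmas \ref{dim} and \ref{primes} now prove theorem \ref{nthm}.

\bigskip

For theorem \ref{mthm} take $N=3$, $m=1$, $s=2$ and $(p_1,p_2)=(7,223)$. The number $39$ has order $3$ modulo $223$, so the group in the theorem is the group $G$ of section \ref{groups}. Its singular set consists of circles. We check admissibility. We have $e_1=2$ and $e_2=74$, which gives (A1). The congruences $223\equiv-1\pmod 7$ and $7^{37}\equiv1\pmod{223}$ give (A2). For (A3), first note that $\delta_1(\zeta,1)=7$. If $\varepsilon\ne1$, then $\delta_1(\zeta,\varepsilon)$ is a totally positive unit of $\Q(\sqrt{21})$, so it has norm $1$. The prime $223$ is inert in this field. Hence the order of the residue class divides $224$, which is prime to $3$.

\bigskip

It remains to prove corollary \ref{mcor}. If $n\ge5$ is odd and $n\not\equiv7\pmod8$, we can take $m\le2<\ell$ in theorem \ref{nthm}. If $(n+1)/2$ is an odd prime, we take $N=\ell=(n+1)/2$.

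In general, write $(n+1)/2=r_1^{a_1}\cdots r_t^{a_t}$ with primes $r_1<\dots<r_t$. Theorem \ref{nthm} gives groups outside $O(n+1)$ as soon as some odd $r_i$ exceeds $m=r_1^{a_1}\cdots r_{i-1}^{a_{i-1}}$. If there is no such $i$, then $(n+1)/2$ is a practical number, by the criterion of Stewart and Sierpi\'nski. There are only $O(x/\log x)$ practical numbers up to $x$; see \cite{Wei} for both facts.

\end{document}
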